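\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\iso}{\cong}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Mar}{\mathrm{Mar}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\co}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\Ainf}{A_\mathrm{inf}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

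\begin{document}

\title[Reduction of $p$-divisible groups]{On the reduction of $p$-divisible groups with prescribed Hodge-Tate periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Ekedahl-Oort type and the Newton polygon of an arbitrary $p$-divisible group over $\co_C$ from the polynomials that are bounded on its lattice of Hodge-Tate periods. This yields an elementary description of the image of the Rapoport-Zink period morphism for every isoclinic $p$-divisible group. We also determine which reductions occur near a given point of the Grassmannian.
\end{abstract}

\maketitle


\section{Introduction}


Let $C$ be a complete algebraically closed extension of $\Q_p$, with valuation ring $\co$ and residue field $k=\co/\m$. The prime $p$ is arbitrary. Choose compatible primitive roots of unity $\zeta_{p^r}$, use them to suppress Tate twists, and set $\pi=\zeta_p-1$.


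\subsection{Reduction on Hodge-Tate period domains}


Scholze-Weinstein \cite{SW13} proved that a $p$-divisible group $G$ over $\co$ of height $h$ and dimension $d$ amounts to a pair $(T,W)$. Here $T=T_p(G)$ is a free $\Z_p$-module of rank $h$, and $W=\Lie(G)\otimes C$ is an arbitrary $d$-dimensional subspace of $T_C$. The Hodge-Tate period domain of a Shimura variety of Hodge type is a subvariety of the Grassmannian of such subspaces. It is divided into Newton strata by the isogeny class of the reduction $G_k$, and into Ekedahl-Oort strata by the isomorphism class of $G_k[p]$, taken with whatever endomorphisms are part of the data. The problem we consider is to read off these invariants from $W$.

The Newton strata were defined by Caraiani-Scholze \cite{CS} using vector bundles on the Fargues-Fontaine curve. By examples of Hartl \cite{Hartl}, the position of $W$ relative to the rational subspaces of $T_C$ does not determine them. Less is known about the Ekedahl-Oort strata. Howard \cite{Howard} computed them for a quaternionic Shimura curve at an odd prime of bad reduction. He noted that in general they were not known to have any structure, and that his method might not reach Hilbert modular surfaces. At primes $p\ge5$ of good reduction, Andreatta \cite{And} bounded the Ekedahl-Oort type from one side in terms of $W$ modulo $\m$.

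We give formulas for both invariants that hold for every $(T,W)$. They involve only polynomial functions on $T$ and on the \emph{period lattice}
\[
\Lambda=\mathrm{image}\big(T^*\to W^*\big),
\]
a finitely generated $\Z_p$-module spanning $W^*=\Omega(G)\otimes C$.


\subsection{Chebyshev constants and Ekedahl-Oort strata}


Let $E$ be a nonempty bounded subset of a finite dimensional $C$-vector space, and write $\|f\|_E=\sup_E|f|$. For a linear form $\ell$, set
\[
c_n(E,\ell)=\inf\big\{\|\ell^n-q\|_E^{1/n} : q \mbox{ a polynomial of degree}<n\big\}.
\]
As $c_n^n$ is submultiplicative, the \emph{Chebyshev constant}
\[
c(E,\ell)=\lim_n c_n(E,\ell)=\inf_n c_n(E,\ell)
\]
exists. Define an $\co$-module
\[
[E]=\{x : |\ell(x)|\le c(E,\ell)\mbox{ for all }\ell\}.
\]
For example, $[\co]=\co$ and $[\Z_p]=\pi\co$.

\begin{bigtheorem}\label{A}
Every $w\in W$, viewed as a linear form on $W^*$, satisfies
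\[
c(\Lambda,w)=|\pi|\cdot\|w\|_{\Lie(G)}
\quad\mbox{and}\quad
c_n(\Lambda,w)\le(pn)^{1/n}c(\Lambda,w).
\]
In particular, $\Omega(G)=\pi^{-1}[\Lambda]$.
\end{bigtheorem}

This is a $p$-adic counterpart of the fact that the Hodge metric of a complex torus is the covolume of its period lattice. When $\Lambda$ is the ring of integers of a finite extension of $\Q_p$, with ramification index $e$ and residue field $\F_q$, it recovers the known valuation $\frac{1}{p-1}-\frac{1}{e(q-1)}$ of the Lubin-Tate period \cite{ST}.

Having found $\Lie(G)\subset T_C$, we obtain $G_k[p]$ by applying the same construction a second time. Let $\co^\flat$ be the tilt of $\co$, with Frobenius $\sigma$. Put $\epsilon=(1,\zeta_p,\zeta_{p^2},\ldots)$ and $\varpi=(\epsilon-1)/(\epsilon^{1/p}-1)$, so that $\co^\flat/(\varpi)\iso\co/(p)$.

\begin{bigtheorem}\label{B}
The module $H=[T+\Lie(G)]$ is a lattice with $\pi T_\co\subset H\subset T_\co$. The preimage $H^\flat\subset T\otimes\co^\flat$ of $H/pT_\co$ is stable under $\sigma$ and $\sigma^{-1}\circ\varpi$. The covariant Dieudonn\'e module of $G_k[p]$ is
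\[
k\otimes_{\sigma,\co^\flat}H^\flat,
\]
with $F$ and $V$ induced by these two operators. This description is functorial in $(T,W)$.
\end{bigtheorem}

By functoriality the theorem keeps track of endomorphisms, whether or not they are ramified at $p$. For Hilbert modular varieties of any dimension $g$, at an unramified prime, the outcome is very simple: the strata are cut out by $g$ relations among $g$ Chebyshev constants. See Corollary \ref{cor:hilbert}.

\begin{remark}
Some limiting process is unavoidable. Already for the modular curve, the ordinary stratum $\mathbb P^1(\Q_p)$ is not defined by finitely many inequalities between absolute values of polynomials.
\end{remark}


\subsection{Markov constants and Newton strata}


The slope of an isoclinic $p$-divisible group is its dimension divided by its height. Denote by $G_k^{\le\lambda}$ the largest $p$-divisible subgroup of $G_k$ whose slopes are at most $\lambda$. A nonzero $w\in W$ determines a line in $\Lie(G_k)$, and we let $\lambda(w)$ be the least $\lambda$ for which $\Lie(G_k^{\le\lambda})$ contains this line.

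Set $\Lambda_m=\Lambda+p^m\co\Lambda$, and define the \emph{Markov constant}
\[
\Mar_n(\Lambda)=\sup\left\{\frac{\|\partial_af\|_\Lambda}{\|f\|_\Lambda} : a\in\Lambda,\ f\neq0,\ \deg f\le n\right\},
\]
where $\partial_a$ is the derivative in the direction $a$.

\begin{bigtheorem}\label{C}
Assume that $d>0$.
\begin{enumerate}
\item If $\lambda$ is the largest slope of $G_k$, there is a constant $A=A(G)$ with
\[
p^{-3}n^\lambda\le\Mar_n(\Lambda)\le An^\lambda\qquad\mbox{for all }n\ge1.
\]
\item For every nonzero $w\in W$ there are constants $A_1,A_2>0$ such that, for all large $m$,
\[
A_1p^{-m/\lambda(w)}\le\log\frac{c(\Lambda_m,w)}{c(\Lambda,w)}\le A_2p^{-m/\lambda(w)}.
\]
\end{enumerate}
\end{bigtheorem}

The second claim recovers the slope filtration of $\Lie(G_k)$, and with it the whole Newton polygon. The first has the advantage of being finite. By Mahler's expansion, a polynomial of degree at most $n$ attains its supremum over $\Lambda$ at a combination of the generators with coefficients in $\{0,\ldots,n\}$, so $\Mar_n(\Lambda)$ is found by linear algebra. As the constant $p^{-3}$ is universal, any strict upper bound on the slopes is certified by a single value of $n$.

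This applies to Grothendieck's problem \cite{Gro} of describing the Hodge filtrations that come from lifts of a given $p$-divisible group up to isogeny. These form the image of the period morphism of \cite{RZ}. Hartl \cite{Hartl}, Faltings \cite{Fal}, and Scholze-Weinstein \cite{SW13} characterized the image by the triviality of a vector bundle, or $\varphi$-module, built from period rings. In the isoclinic case we can remove the period rings from the answer.

\begin{bigtheorem}\label{D}
Let $\mathbb X$ be an isoclinic $p$-divisible group over $\overline\F_p\subset k$ of height $h$ and dimension $d$, with $0<d<h$, and let $D$ be its covariant Dieudonn\'e module. Given a subspace $\Fil\subset D_C$ of codimension $d$, let $\Gamma$ be the image of
\[
\End(\mathbb X)\to\Hom_C(\Fil,D_C).
\]
Then $\Fil$ lies in the image of the period morphism if and only if
\[
\Mar_n(\Gamma)<p^{-3}n^{(h-d+1)/h}\qquad\mbox{for some }n\ge1.
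\]
\end{bigtheorem}


\subsection{Closure relations}


Our last result describes how the strata fit together. Call $Y$ a \emph{degeneration} of $G_k$ if there is a $p$-divisible group over $k[[t]]$ with special fiber $Y$, whose geometric generic fiber is isomorphic to the base change of $G_k$. For a point $W'$ of the Grassmannian $X(C)=\mathrm{Gr}_d(T_C)$, write $G'$ and $\Lambda'$ for the associated group and period lattice.

\begin{bigtheorem}\label{E}
Assume that $k=\overline\F_p$ and $0<d<h$. As $W'$ runs over any sufficiently small neighborhood of $W$ in $X(C)$, the reductions $G'_k$ that occur are exactly the degenerations of $G_k$. Moreover, the following are equivalent:
\begin{enumerate}
\item $G_k$ is isoclinic,
\item the isomorphism class of $G'_k[p]$ is constant near $W$,
\item the length of $\co\Lambda'/[\Lambda']$ is constant near $W$.
\end{enumerate}
\end{bigtheorem}

Thus $W$ lies in the closure of an Ekedahl-Oort stratum of $X(C)$ precisely when $G_k$ has a degeneration of that type, and the interior of a stratum is its isoclinic part. Nearby points have \emph{more special} reduction. For isogeny classes this reversal is known from \cite{CS}, \cite{Hansen}, and \cite{Vie}; Theorem \ref{E} establishes it for isomorphism classes.


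\subsection{Methods}


We show that a Chebyshev constant lies between the Carath\'eodory and Kobayashi metrics of a group of characters. The two metrics agree when the group is a polydisc. This is the case for the generic fiber of $G$, and also for a tubular neighborhood of it that we construct from the Breuil-Kisin-Fargues module.

The pairing between polynomials and functions on a character group is that of $p$-adic Fourier theory. It is due to Amice \cite{Amice}, Katz \cite{Katz}, and Schneider-Teitelbaum \cite{ST}, and for general $(T,W)$ to Kings-Sprang \cite{KS} and Graham-van Hoften-Howe \cite{GHH}. Integral structures in the Lubin-Tate case are studied in \cite{BK}, \cite{AB}, and \cite{BS}, and our Proposition \ref{prop:key} is in the spirit of the estimates of Bannai-Kobayashi \cite{BK}. Chebyshev constants in several variables go back to Zaharjuta \cite{Zah}, and to Rumely-Lau \cite{RL} over nonarchimedean fields.


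\subsection{Notation and conventions}


We normalize $|p|=1/p$ and $\ord(p)=1$. A \emph{lattice} in a $C$-vector space is a finitely generated spanning $\co$-submodule $L$. It is the unit ball of a norm $\|\cdot\|_L$, its dual is $L^\vee$, and we regard $\m L$ as an open polydisc. The \emph{length} of $\bigoplus\co/(x_i)$ is $\sum\ord(x_i)$. The open unit disc is $\D$. We will often use Legendre's bound
\begin{equation}\label{legendre}
|\pi|^n\le|n!|\le p^j|\pi|^n\qquad(0\le n<p^j).
\end{equation}


\section{The Hodge-Tate lattice}


In this section $G$ is the $p$-divisible group of an arbitrary pair $(T,W)$. We construct the lattice $H$ of Theorem \ref{B} from integral $p$-adic Hodge theory, and realize it as the tangent lattice of a polydisc.


\subsection{The generic and special fibers}


Let $\B$ be the rigid analytic group of characters $T^*\to1+\m$, and write $z^a$ for the value of $z\in\B$ at $a\in T^*$. The logarithm $\log:\B\to T_C$ is \'etale, its kernel is the torsion subgroup, and $\exp$ is a section over $\pi\m T_\co$.

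The dual group $G^\vee$ corresponds to $(T^*,W^\perp)$. By \cite{Far19} and \cite[\S5.2]{SW13}, the equality $T^*=\Hom(G,\mu_{p^\infty})$ identifies the rigid generic fiber of $G$ with
\[
\log^{-1}(W)\subset\B.
\]
If $Z=(Z_1,\ldots,Z_d)$ are coordinates on the formal group of $G$, they identify the identity component $G^0$ of $\log^{-1}(W)$ with $\D^d$, and $\Lie(G)\subset W$ with the standard lattice in its tangent space.

\begin{lemma}\label{lem:constant}
Fix a ring-theoretic section $k\to\co/(p)$. There is a divisor $\beta\in\m$ of $p$ for which the identity of $G_k$ lifts to an isomorphism
\[
G\otimes_\co\co/(\beta)\iso G_k\otimes_k\co/(\beta).
\]
\end{lemma}

\begin{proof}
By \cite[Theorem 5.1.4]{SW13}, the group $G\otimes\co/(p)$ is isogenous to one defined over $\overline\F_p$. It therefore comes from an $\co/(p)$-point of a Rapoport-Zink space, and this point factors through an affine $\overline\F_p$-scheme of finite type. Composing with $\co/(p)\to k\to\co/(p)$ gives a second point. The two agree modulo $\m$, and so modulo some $\beta$.
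\end{proof}


\subsection{Breuil-Kisin-Fargues modules}


Let $\Ainf$ be the ring of Witt vectors of $\co^\flat$, with its Frobenius $\sigma$ and its surjection $\Theta:\Ainf\to\co$. Set
\[
\mu=[\epsilon]-1,\qquad\nu=\sigma^{-1}(\mu),\qquad\xi=\mu/\nu.
\]
Then $\xi$ generates $\ker\Theta$ and reduces to $\varpi$ modulo $p$, while $\Theta(\nu)=\pi$.

For $n\ge0$ let $B_n$ be the completion of $\Ainf[1/p]$ along the kernel of $\Theta\sigma^n$. It is a discrete valuation ring, and $\sigma:B_{n+1}\iso B_n$. If $n\ge1$ then $\nu$ is a uniformizer of $B_n$, and $\xi$ is a unit. By \cite[Lemma 3.23]{BMS}, an element of $\Ainf$ killed by $\Theta\sigma^n$ for all $n\ge1$ is divisible by $\nu$. Hence
\begin{equation}\label{intersection}
\Ainf=\{f\in\Ainf[1/\nu] : f\in B_n\mbox{ for all }n\ge1\}.
\end{equation}
Define $B_n$-lattices $\Xi_n=\{f\in T\otimes B_n:\Theta\sigma^n(f)\in W\}$.

The following is \cite[Theorems 14.1.1 and 14.4.1, Corollary 14.4.4]{SW20}, combined with \cite[Lemma 4.26]{BMS}. It holds for all $p$.

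\begin{theorem}[Fargues, Scholze-Weinstein]\label{thm:BKF}
There is a free $\Ainf$-submodule $M'\subset T\otimes\Ainf[1/\mu]$ of rank $h$, functorial in $G$, such that
\[
M'[1/\mu]=T\otimes\Ainf[1/\mu],\quad M'\subset\sigma(M')\subset\sigma(\xi)^{-1}M',\quad\xi M'\otimes B_0=\Xi_0.
\]
Its base change to the Witt vectors of $k$, with $F$ induced by $\sigma(\xi)\sigma$ and $V$ by $\sigma^{-1}$, is the covariant Dieudonn\'e module of $G_k$.
\end{theorem}

To fix the normalization, $M'=\Ainf$ for $\Q_p/\Z_p$ and $M'=\mu^{-1}\Ainf$ for $\mu_{p^\infty}$. We will work with the twist $M=\sigma^{-1}(\mu M')$, on which the two operators become $\sigma$ and $\sigma^{-1}\circ\xi$. The next lemma is only a restatement of Fargues' correspondence \cite{Far15}.

\begin{lemma}\label{lem:M}
We have
\[
M=\{f\in T\otimes\Ainf:\Theta\sigma^n(f)\in W\mbox{ for all }n\ge1\}.
\]
The module attached in the same way to $G^\vee$ is $\nu\cdot\Hom(M,\Ainf)$.
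\end{lemma}

\begin{proof}
Theorem \ref{thm:BKF} gives $M[1/\nu]=T\otimes\Ainf[1/\nu]$ and $M\otimes B_1=\Xi_1$, and shows that $\sigma(M)$ and $M$ agree after inverting $\xi$. Thus $\sigma(M\otimes B_{n+1})=M\otimes B_n$ for $n\ge1$, and by induction $M\otimes B_n=\Xi_n$.

Apply (\ref{intersection}) to coordinates in a basis of $M$. It shows that $M$ consists of those $f\in T\otimes\Ainf[1/\nu]$ lying in $\Xi_n$ for all $n\ge1$. Applied to a basis of $T$, it shows that such $f$ lie in $T\otimes\Ainf$. This proves the first claim. The same argument proves the second, as $\nu\cdot\Hom(\Xi_n,B_n)$ is the lattice $\Xi_n$ of $(T^*,W^\perp)$.
\end{proof}

Define the \emph{Hodge-Tate lattice} $H(G)=\Theta(M)$. The lemma implies
\begin{equation}\label{duality}
\pi T_\co\subset H(G)\subset T_\co,\qquad H(G^\vee)=\pi H(G)^\vee.
\end{equation}


\subsection{A tubular neighborhood}


By a \emph{curve} we mean an analytic map $\gamma:\D\to\B$ with $\gamma(0)=1$. As in Cartier theory, each $f\in T\otimes\Ainf$ determines a curve $\gamma_f$ with
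\begin{equation}\label{curve}
\log\gamma_f(t)=\sum_{n\ge0}\Theta\sigma^n(f)\,\frac{t^{p^n}}{p^n}.
\end{equation}
Indeed, we may assume $T=\Z_p$ and write $f=\sum p^i[x_i]$. Then $\gamma_f(t)=\prod_i\mathrm{AH}(\Theta([x_i])t)^{p^i}$, where $\mathrm{AH}$ is the Artin-Hasse exponential.

\begin{lemma}\label{lem:lie}
We have $H(G)\cap W=\Lie(G)$.
\end{lemma}

\begin{proof}
If $f\in M$ and $\Theta(f)\in W$, then $\gamma_f$ takes values in $G^0\iso\D^d$. Its tangent vector $\Theta(f)$ therefore lies in $\Lie(G)$.

Conversely, any $w\in\Lie(G)$ is tangent to a curve $\gamma$ in $G^0$. Let $w_n/p^n\in W$ be the coefficient of $t^{p^n}$ in $\log\gamma$, so that $w_0=w$. We claim that for every $r\ge1$ there is an $f\in T\otimes\Ainf$ with $\Theta\sigma^n(f)=w_n$ for $0\le n<r$. This may be checked one coordinate at a time. Writing a coordinate of $\gamma$ as $\prod_{i\ge1}(1-x_it^i)^{-1}$ with $x_i\in\co$, the corresponding coordinate of $w_n$ is
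\[
\sum_{i\le n}p^ix_{p^i}^{p^{n-i}}.
\]
The element $\xi_i=\mu/\sigma^{-i}(\mu)$ is sent by $\Theta\sigma^n$ to $p^i$ if $i\le n$, and to $0$ otherwise. So we may take $\sum_{i<r}\xi_i[y_i^{1/p^i}]$, where $\Theta([y_i])=x_{p^i}$.

As $\Theta\sigma^n$ kills $\sigma^{-r}(\mu)$ for $n\ge r$, Lemma \ref{lem:M} shows that $\sigma^{-r}(\mu)f\in M$. Hence $(\zeta_{p^r}-1)w\in H(G)$. Letting $r\to\infty$ gives $\|w\|_{H(G)}\le1$.
\end{proof}

\begin{proposition}\label{prop:tube}
The identity component of $\log^{-1}(W+\m H(G))$ is isomorphic to $\D^h$, in such a way that $1$ corresponds to the origin and $H(G)$ to the standard tangent lattice.
\end{proposition}

\begin{proof}
Choose $f_1,\ldots,f_{h-d}\in M$ whose images form a basis of the free $\co$-module $H(G)/(H(G)\cap W)$. By (\ref{curve}) and Lemma \ref{lem:M},
\[
\log\prod_i\gamma_{f_i}(t_i)\equiv\sum_it_i\Theta(f_i)\pmod W.
\]
Thus $\prod_i\gamma_{f_i}(t_i)$ is a section of the homomorphism $\log^{-1}(W+\m H(G))\to\D^{h-d}$ given by the logarithm modulo $W$. The kernel is $\log^{-1}(W)$, so we obtain an isomorphism of rigid spaces
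\[
\log^{-1}(W)\times\D^{h-d}\iso\log^{-1}(W+\m H(G)).
\]
It carries the tangent lattice of $G^0\times\D^{h-d}$ to $\Lie(G)+\sum\co\,\Theta(f_i)$, which is $H(G)$ by Lemma \ref{lem:lie}.
\end{proof}


\section{Bounding the Chebyshev constants}
\label{s:bounds}


No $p$-divisible group appears in this section. We fix subspaces $U_0\subset U\subset T_C$ and a lattice $L\subset U$, and define
\[
N=U_0+\pi\m L,\qquad N^\circ=U_0^\perp\cap L^\vee\subset U^*.
\]
We will compare the rigid analytic group $\B_N=\log^{-1}(N)$ with the bounded set
\[
E=T^*|_U+N^\circ\subset U^*.
\]
Write $\B_N^0$ for the identity component of $\B_N$.


\subsection{Polynomials as differential operators}


A polynomial $f$ on $U^*$ is a differential operator with constant coefficients on $U$. If $\Phi$ is analytic near $1\in\B_N$, let $\langle\Phi,f\rangle$ be the value at $0$ of this operator applied to $\Phi\circ\exp$.

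Each $x\in U^*$ determines a germ $e^x(z)=\exp(x(\log z))$, and
\[
\langle e^x,f\rangle=f(x),\qquad\langle e^x\Phi,f\rangle=\langle\Phi,f(x+\cdot)\rangle.
\]
If $x=a|_U+y\in E$, with $a\in T^*$ and $y\in N^\circ$, then $e^x$ extends to the function $z^a\exp(y(\log z))$. This is analytic and bounded by $1$ on $\B_N$.

\begin{proposition}\label{prop:key}
If $\Phi$ is analytic and bounded by $1$ on $\B_N^0$, and $f$ has degree at most $n$ with $n\ge1$, then
\[
|\langle\Phi,f\rangle|\le(pn)^{2h}\|f\|_E.
\]
\end{proposition}

\begin{proof}
Choose $j$ with $n<p^j\le pn$, and consider the lattice $J=N^\circ+p^jT_\co^*|_U$ in $U^*$. We first claim that
\begin{equation}\label{thicken}
\|f\|_{E+J}=\|f\|_E.
\end{equation}
For $y\in N^\circ$, the Mahler coefficients of the polynomial $x\mapsto f(x|_U+y)$ on $T_C^*$ are bounded by $\|f\|_E$. It therefore suffices to see that $\binom xi$ is bounded by $1$ on $\Z_p+p^j\co$ when $i<p^j$. This follows from Vandermonde's identity, as $|\binom xi|=|x/i|\le1$ for $x\in p^j\co$ and $0<i<p^j$.

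Extend $\Phi$ by zero to $\B_N$. Letting $a$ run over representatives of $T^*/p^jT^*$, we have
\[
\Phi(z)=\sum_az^a\Phi_a(z),\qquad\Phi_a(z)=p^{-jh}\sum_{\eta\in\B[p^j]}(z\eta)^{-a}\Phi(z\eta).
\]
Each $\Phi_a$ is bounded by $p^{jh}$ and invariant under $\B[p^j]$. It descends along the Galois cover $z\mapsto z^{p^j}$ to a function $\Psi_a$ on $\B_{p^jN}$. Since
\[
J^\vee=(U_0+L)\cap p^{-j}T_\co,
\]
the germ $\Phi_a(\exp v)=\Psi_a(\exp p^jv)$ extends to the polydisc $\pi\m J^\vee$, and is bounded there by $p^{jh}$.

Use a basis of $J^\vee$ and the dual basis of $J$ to expand
\[
\Phi_a(\exp v)=\sum_\alpha b_\alpha v^\alpha,\qquad f(a|_U+x)=\sum_{|\alpha|\le n}f_\alpha x^\alpha.
\]
Cauchy's estimate gives $|b_\alpha|\le p^{jh}|\pi|^{-|\alpha|}$, and (\ref{thicken}) gives $|f_\alpha|\le\|f\|_E$. By (\ref{legendre}), $|\alpha!|\le p^{jh}|\pi|^{|\alpha|}$ when $|\alpha|\le n$. Hence
\[
|\langle z^a\Phi_a,f\rangle|=\Big|\sum_\alpha\alpha!\,b_\alpha f_\alpha\Big|\le p^{2jh}\|f\|_E.
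\]
Now sum over $a$.
\end{proof}


\subsection{Functions and curves}


Bounded functions on $\B_N^0$ give lower bounds for Chebyshev constants, and curves give upper bounds.

\begin{proposition}\label{prop:sandwich}
Let $w\in U$.
\begin{enumerate}
\item If $\Phi$ is analytic and bounded by $1$ on $\B_N^0$, with $\Phi(1)=0$, then $c(E,w)\ge|\pi|\cdot|d\Phi(w)|$.
\item If there is a curve in $\B_N$ with tangent vector $w$, then $c_n(E,w)\le(pn)^{1/n}|\pi|$ for all $n$. In particular $c(E,w)\le|\pi|$.
\end{enumerate}
\end{proposition}

\begin{proof}
The function $\Phi^n$ vanishes to order at least $n$ at $1$. If $\deg q<n$, it follows that $\langle\Phi^n,w^n-q\rangle=n!\,d\Phi(w)^n$. Proposition \ref{prop:key} and (\ref{legendre}) give
\[
|\pi|\cdot|d\Phi(w)|\le(pn)^{2h/n}c_n(E,w),
\]
and we let $n\to\infty$.

If $\gamma$ is a curve as in (2), expand
\[
e^x(\gamma(t))=\sum_nP_n(x)t^n.
\]
Then $P_n$ is a polynomial on $U^*$, equal to $w^n/n!$ plus terms of lower degree. For $x\in E$ the left hand side is bounded by $1$ on $\D$, so $\|P_n\|_E\le1$. Thus $c_n(E,w)^n\le|n!|\le pn|\pi|^n$.
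\end{proof}

\begin{corollary}\label{cor:polydisc}
Suppose $\B_N^0$ is isomorphic to an open unit polydisc centered at $1$, with tangent lattice $L_0\subset U$. Then
\[
c(E,w)=|\pi|\cdot\|w\|_{L_0},\qquad c_n(E,w)\le(pn)^{1/n}c(E,w)
\]
for all $w\in U$, and $[E]=\pi L_0^\vee$.
\end{corollary}

\begin{proof}
We may assume $\|w\|_{L_0}=1$. Apply the proposition to a coordinate function with $|d\Phi(w)|=1$, and to the linear curve with tangent vector $w$.
\end{proof}


\section{Computing the reduction}


We return to the group $G$ attached to $(T,W)$, and prove Theorems \ref{A} through \ref{D} by making different choices of $U_0$, $U$, and $L$ in \S\ref{s:bounds}.


\subsection{The Lie algebra and the $p$-torsion}


\begin{proof}[Proof of Theorem \ref{A}]
Take $U_0=U=W$. Then $E=\Lambda$ and $\B_N^0=G^0$, and Corollary \ref{cor:polydisc} applies with $L_0=\Lie(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
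Take $U_0=W$, $U=T_C$, and $L=\pi^{-1}H(G)$. By (\ref{duality}) and Lemma \ref{lem:lie},
\[
N^\circ=W^\perp\cap H(G^\vee)=\Lie(G^\vee).
\]
Proposition \ref{prop:tube} allows us to apply Corollary \ref{cor:polydisc} with $L_0=H(G)$, and so
\[
[T^*+\Lie(G^\vee)]=\pi H(G)^\vee=H(G^\vee).
\]
Exchanging $G$ and $G^\vee$ shows that $H=H(G)$.

The free module $M$ lies between $\nu T\otimes\Ainf$ and $T\otimes\Ainf$, and the image $\epsilon^{1/p}-1$ of $\nu$ in $\co^\flat$ has valuation $1/(p-1)\le\ord(\varpi)$. It follows that $M/pM\to T\otimes\co^\flat$ is injective, and that its image contains $\varpi T\otimes\co^\flat$. Modulo $\varpi$ this image is $\Theta(M)/pT_\co$. Therefore $M/pM=H^\flat$, and the remaining claims follow from Theorem \ref{thm:BKF}.
\end{proof}

\begin{remark}
For the Shimura curve of \cite{Howard}, the period lattice of $G^\vee$ at a point $\tau\in C^\times$ consists of the vectors
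\[
(x_0,x_1)=(a+\tau b,\ \overline a+p\tau^{-1}\overline b),\qquad a,b\in\Z_{p^2}.
\]
If $0\le\ord(\tau)\le1$ then $x_0^p-x_1\equiv(\tau^p-p\tau^{-1})b^p\pmod p$. The two terms have the same size on the circle $\ord(\tau)=1/(p+1)$ found there, and their ratio $p/\tau^{p+1}$ is the function that separates the strata on that circle.
\end{remark}


\subsection{Hilbert modular varieties}


Let $K/\Q_p$ be unramified of degree $g$. Index the embeddings $j_i:\co_K\to\co$ by $\Z/g\Z$, so that $j_i\equiv j_{i-1}^p\pmod p$. Take $T=\co_K^2$. A point $\tau=([u_i:v_i])_i$ of $\mathbb P^1(C)^g$, normalized by $\max(|u_i|,|v_i|)=1$, determines a map
\[
T\to C^g,\qquad(a,b)\mapsto\big(u_ij_i(a)+v_ij_i(b)\big)_i.
\]
Let $\Lambda_\tau$ be its image, and $W$ the kernel of its $C$-linear extension. The period domain of a Hilbert modular variety at an unramified prime is a product of such spaces $\mathbb P^1(C)^g$.

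The action of $\co_K$ decomposes $\Omega(G^\vee)=\bigoplus\Omega_i$ into lines. Over $\co/(p)$, the Verschiebung of $G^\vee$ induces the partial Hasse invariants $\mathrm{Ha}_i:\Omega_i/p\to\sigma^*(\Omega_{i-1}/p)$. The Ekedahl-Oort strata are indexed by the set of $i$ for which $\mathrm{Ha}_i$ vanishes over $k$; see \cite{GO} and \cite{VW}.

\begin{corollary}\label{cor:hilbert}
Let $x_i$ be the coordinates on $C^g$, and set $r_i=c(\Lambda_\tau,x_i)/|\pi|$. Then $\mathrm{Ha}_i$ is nonzero over $k$ if and only if $r_i=r_{i-1}^p$.
\end{corollary}

\begin{proof}
As $\Lambda_\tau$ is the period lattice of $G^\vee$, Theorem \ref{A} shows that $\Omega_i$ is the disc of radius $r_i$ on the $i$-th axis. Trivialize each $\Omega_i$, and let $y_i(t)\in\co$ be the components of $\HT(t)$ for $t\in T$. As $t$ varies, the $y_i(t)$ generate an ideal $(\rho_i)$ with $|\rho_i|=1/r_i$.

The form $\HT(t)$ is the pullback of $dz/z$ by $t:G^\vee\to\mu_{p^\infty}$. Homomorphisms commute with Verschiebung, which is the identity on $\mu_{p^\infty}$. Hence $\mathrm{Ha}_i\cdot y_i(t)=y_{i-1}(t)^p$ in $\co/(p)$, and we have an equality of ideals
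\[
(\mathrm{Ha}_i\cdot\rho_i)=(\rho_{i-1}^p)\subset\co/(p).
\]
This proves the claim once we know that $\rho_i\notin p\co$. The compact set $x_i(\Lambda_\tau)\subset\co$ is covered by finitely many discs of radius less than $1$. Thus $c(\Lambda_\tau,x_i)<1$, and $|\rho_i|>|\pi|\ge|p|$.
\end{proof}


\subsection{The Newton slopes}


Let $Y$ be a connected $p$-divisible group over $k$. In its ring of formal functions, let $I_s$ be the ideal generated by the $p^s$-th powers of the coordinates, and $J_m$ the ideal of $Y[p^m]$. If $D$ is the covariant Dieudonn\'e module, then $J_m\subset I_s$ is equivalent to $p^mD\subset V^sD$, and similarly for the reverse inclusions. The Dieudonn\'e-Manin classification therefore provides a constant $\kappa\ge0$ with the following properties.
\begin{itemize}
\item[(a)] If all slopes of $Y$ are at most $\lambda$, then $J_m\subset I_s$ for $s\le m/\lambda-\kappa$.
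\item[(b)] If all slopes of $Y$ are at least $\lambda$, then $I_s\subset J_m$ for $s\ge m/\lambda+\kappa$.
\item[(c)] If $J_m\subset I_s$ and $s\ge1$, then all slopes of $Y$ are at most $m/s$.
\end{itemize}

Fix $\beta$ as in Lemma \ref{lem:constant}, and choose the coordinates $Z$ so that the group law modulo $\beta$ has coefficients in $k$. We are free to replace $\beta$ by a divisor lying in $\m$. Let $G(\beta)\subset G^0$ be the polydisc $|Z_i|\le|\beta|$.

For $m\in\Z$ take $U_0=0$, $U=W$, and $L=p^{-m}(W\cap T_\co)$ in \S\ref{s:bounds}, and write $\B_m$ for $\B_N$. The corresponding set $E$ is $\Lambda_m$. For $m_0$ large enough we have $G(\beta)\subset\B_{m_0}$, as $\log$ is bounded on $G(\beta)$. We also have $\B^0_{-m_0}\subset G(\beta)$, as $\B^0_{-m_0}$ is the exponential of a small polydisc. Thus, for $z\in G^0$ and $m\ge0$,
\begin{equation}\label{squeeze}
z\in\B^0_{m-m_0}\implies z^{p^m}\in G(\beta)\implies z\in\B_{m+m_0}.
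\end{equation}

\begin{proof}[Proof of Theorem \ref{C}(1)]
Expand
\[
e^x=\sum_\alpha P_\alpha(x)Z^\alpha,\qquad\log=\sum_\alpha w_\alpha Z^\alpha,
\]
with $w_\alpha\in W$. Each $P_\alpha$ is a polynomial on $W^*$ of degree at most $|\alpha|$. It satisfies $\|P_\alpha\|_\Lambda\le1$ and $\partial_aP_\alpha(0)=a(w_\alpha)$.

We begin with the lower bound. These properties of $P_\alpha$, together with Theorem \ref{A}, show that
\[
|\pi|\cdot\|w_\alpha\|_{\Lie(G)}=c(\Lambda,w_\alpha)\le\|w_\alpha\|_\Lambda\le\Mar_n(\Lambda)
\]
whenever $|\alpha|\le n$. Let $m$ be the least integer with $\Mar_n(\Lambda)<p^m|\pi|^2$. Linear forms show that $\Mar_n(\Lambda)\ge1$, so $m\ge1$, and by minimality $p^m\le p^3\Mar_n(\Lambda)$. We have $p^mw_\alpha\in\pi\m\Lie(G)$ for $|\alpha|\le n$.

Invariant derivations from $\Lie(G)$ preserve $\co[[Z]]$. Hence, in a basis of $\Lie(G)$, each $Z_i(\exp v)$ is a series in the $v^\alpha/\alpha!$ with coefficients in $\co$ and no constant term. By (\ref{legendre}), the series
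\[
Z_i(z^{p^m})=Z_i(\exp(p^m\log z))
\]
then has coefficients in $\m$ in all degrees up to $n$. In other words, multiplication by $p^m$ on the formal group of $G_k$ vanishes to order greater than $n$. A homomorphism with zero differential factors through Frobenius. Applying this repeatedly gives $J_m\subset I_s$, where $s$ is the least integer with $p^s>n$. By (c),
\[
n^\lambda<p^{s\lambda}\le p^m\le p^3\Mar_n(\Lambda).
\]

For the upper bound keep the same $s$, and now set $m=\lceil\lambda(s+\kappa)\rceil$ and $l=m+m_0$. Note that $p^l=O(n^\lambda)$. By (a), the components of multiplication by $p^m$ lie in the ideal $(\beta,Z_1^{p^s},\ldots,Z_d^{p^s})$. It follows from (\ref{squeeze}) that $\B_l$ contains the polydisc $|Z_i|\le|p|^{1/n}$. For $x\in\Lambda_l$ the function $e^x$ is bounded by $1$ on this polydisc, so $|P_\alpha(x)|\le p^{|\alpha|/n}$.

Let $\deg f\le n$, and $r\ge1$. The truncation $\Phi=\sum_{|\alpha|\le nr}P_\alpha(x)Z^\alpha$ is bounded by $p^r$ on all of $G^0$, and $\langle\Phi,f^r\rangle=f(x)^r$. Proposition \ref{prop:key}, with $U_0=U=W$, gives
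\[
|f(x)|^r\le p^r(pnr)^{2h}\|f\|_\Lambda^r.
\]
Letting $r\to\infty$, we find $\|f\|_{\Lambda_l}\le p\|f\|_\Lambda$. For $a,x\in\Lambda$ the polynomial $t\mapsto f(x+p^lta)$ is therefore bounded by $p\|f\|_\Lambda$ on $\co$. The same bound holds for its linear coefficient, and so $\Mar_n(\Lambda)\le p^{l+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(2)]
Scale $w$ so that $\|w\|_{\Lie(G)}=1$, and hence $c(\Lambda,w)=|\pi|$. Let $\overline w\in\Lie(G_k)$ be its reduction, and put $\lambda=\lambda(w)$. We may assume that $w\equiv\overline w\pmod\beta$.

Choose a formal curve in $G_k^{\le\lambda}$ with tangent vector $\overline w$. Lift its base change to $\co/(\beta)$ to a curve $\gamma$ in $G^0$ with tangent vector $w$. Let $m$ be large, and $s=\lfloor m/\lambda-\kappa\rfloor$. By (a), the coordinates of $\gamma(t)^{p^m}$ lie in the ideal $(\beta,t^{p^s})$. If $\ord(b)=p^{-s}$, then (\ref{squeeze}) shows that $\gamma(bt)$ is a curve in $\B_{m+m_0}$. Proposition \ref{prop:sandwich}(2) yields
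\[
c(\Lambda_{m+m_0},w)\le|\pi|\cdot|p|^{-p^{-s}},
\]
which is the upper bound.

Now let $Y$ be the quotient of $G_k$ by its largest $p$-divisible subgroup with slopes less than $\lambda$. Its slopes are at least $\lambda$, and $\overline w$ has nonzero image in $\Lie(Y)$. Choose a coordinate on $Y$ whose differential does not kill this image. Pull it back to $G_k\otimes\co/(\beta)$, and lift the result to $\Phi\in\co[[Z]]$ without constant term. Then $|d\Phi(w)|=1$.

Let $s=\lceil m/\lambda+\kappa\rceil$. By (b), $\Phi^{p^s}$ lies in the ideal generated by $\beta$ and the components of multiplication by $p^m$. By (\ref{squeeze}), $|\Phi|\le|\beta|^{p^{-s}}$ on $\B^0_{m-m_0}$. Proposition \ref{prop:sandwich}(1) yields
\[
c(\Lambda_{m-m_0},w)\ge|\pi|\cdot|\beta|^{-p^{-s}},
\]
which is the lower bound.
\end{proof}


\subsection{The image of the period morphism}


Let $\infty$ be the point of the Fargues-Fontaine curve $\mathcal X$ determined by $C$. We use two results of Scholze-Weinstein. First, the slopes of the reduction attached to $(T,W)$ are the Harder-Narasimhan slopes of the vector bundle lying between $T\otimes\co_{\mathcal X}$ and $T\otimes\co_{\mathcal X}(\infty)$ whose image at $\infty$ is $W$; see \cite[Theorem 5.1.4 and Proposition 5.1.6]{SW13}. Second, let $\mathscr E$ be the bundle of $\mathbb X$, whose fiber at $\infty$ is $D_C$. Then $\Fil$ is in the image of the period morphism if and only if
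\[
\mathscr F=\ker\big(\mathscr E\to i_{\infty*}(D_C/\Fil)\big)
\]
is trivial \cite[Theorem C]{SW13}.

\begin{proof}[Proof of Theorem \ref{D}]
The bundle $\mathscr E$ is semistable of slope $d/h$, so $\mathscr E^\vee\otimes\mathscr E=\End(\mathbb X)\otimes\co_{\mathcal X}$. Let $T\subset\End(\mathbb X)\otimes\Q_p$ be the $\Z_p$-lattice dual to $\End(\mathbb X)$ under the trace pairing, and set
\[
W=\Hom_C(D_C,\Fil)\subset\End_C(D_C)=T_C.
\]
The annihilator of $W$ consists of the endomorphisms vanishing on $\Fil$. Thus the period lattice of $(T,W)$ is $\Gamma$.

The bundle attached to $(T,W)$ is $\mathscr E^\vee\otimes\mathscr F(\infty)$. Its largest slope is $(h-d)/h+\delta$, where $\delta$ is the largest slope of $\mathscr F$. As $\mathscr F$ has rank $h$ and degree $0$, we have $\delta=0$ if it is trivial, and $\delta\ge1/h$ if it is not. By Theorem \ref{C}(1), the stated inequality holds for all large $n$ in the first case, and for no $n$ in the second.
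\end{proof}


\section{Degenerations}
\label{s:degen}


Throughout \S\ref{s:degen} we assume $k=\overline\F_p$ and $0<d<h$. We prove Theorem \ref{E} by placing $G$ in a proper family. The use of the Hodge-Tate morphism modulo powers of $p$ on finite covers follows \cite{PS}.


\subsection{An auxiliary Shimura variety}


Choose an imaginary quadratic field in which $p$ splits, and a central division algebra of degree $h$ over it, split above $p$, with an involution of the second kind of signature $(d,h-d)$. Take hyperspecial level at $p$ and small level away from $p$. The resulting PEL moduli space is a smooth projective $\Z_p$-scheme $S$; see \cite[\S5]{Kot}. Its universal abelian scheme has $p$-divisible group $(\mathcal G\times\mathcal G^\vee)^h$, with $\mathcal G$ of height $h$ and dimension $d$. We need the following facts.
\begin{itemize}
\item[(i)] Lifting a point of $S$ along a nilpotent thickening, on which $p$ is nilpotent, is equivalent to lifting $\mathcal G$. This is the Serre-Tate theorem.
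\item[(ii)] Every $p$-divisible group over $k$ of height $h$ and dimension $d$ is a fiber of $\mathcal G$, and the Ekedahl-Oort strata of $S_k$ are quasi-affine \cite{VW}.
\item[(iii)] The points of $S_k$ where $\mathcal G$ is geometrically isomorphic to $G_k$ form a locally closed subset $\mathcal C$, the \emph{central leaf}. It is finite if and only if $G_k$ is isoclinic \cite{Oort,Man,Ham}.
\item[(iv)] The line bundle $\omega=\det\Omega(\mathcal G)$ is ample on $S_k$.
\end{itemize}
For (iv), the product of $\omega$ and $\det\Omega(\mathcal G^\vee)$ is ample because the Hodge bundle is. Their ratio is the determinant of the de Rham bundle of $\mathcal G$. Comparing the Hodge and conjugate filtrations shows that this is isomorphic to its Frobenius pullback, and so is torsion.

The degenerations of $G_k$ are exactly the fibers of $\mathcal G$ at $k$-points of the closure $\overline{\mathcal C}$. Indeed, such a point is the image of the closed point under a map $\mathrm{Spec}\,k[[t]]\to S_k$ that sends the generic point into $\mathcal C$. Conversely, every family over $k[[t]]$ is a pullback of $\mathcal G$, by (i) and (ii).

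\begin{lemma}\label{lem:lift}
Let $C'/C$ be complete and algebraically closed, with valuation ring $\co'$ and residue field $k'$. Any $y\in S(k')$ with an isomorphism $\mathcal G_y\iso G_{k'}$ lifts to an $x\in S(\co')$ with an isomorphism $\mathcal G_x\iso G_{\co'}$.
\end{lemma}

\begin{proof}
Choose a section $k'\to\co'/(p)$. By Lemma \ref{lem:constant}, it turns $y$ into a point of $S(\co'/(\beta))$ at which $\mathcal G\iso G$. Use (i) to lift this point modulo every power of $p$.
\end{proof}


\subsection{Points with nearby periods}


Let $\mathscr S$ be the adic generic fiber of $S_\co$, and $\mathrm{sp}:\mathscr S\to S_k$ the specialization map. The space $\mathscr S$ is compact in the constructible topology, and preimages under $\mathrm{sp}$ of closed sets are closed and constructible. Every nonempty constructible subset of $\mathscr S$ contains a $C$-point \cite[\S4]{Huber}.

Represent $x\in\mathscr S$ by a map from $\mathrm{Spa}(C_x,C_x^+)$, with $C_x$ complete and algebraically closed. This is a $C_x^+$-point of $S$. Let $\co_x\supset C_x^+$ be the rank one valuation ring of $C_x$, let $k_x$ be its residue field, and let $R_x\subset k_x$ be the image of $C_x^+$. Then $\mathrm{sp}(x)$ is the center of the valuation ring $R_x$ on $S_k$. Write $\mathcal G_x$ for the pullback of $\mathcal G$ to $\co_x$.

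Put $Q=W^\perp\cap T_\co^*$. For $r\ge1$, let $\mathscr U_r$ be the set of $x$ admitting an isomorphism $T^*\iso T_p(\mathcal G_x^\vee)$ under which
\[
\HT(Q)\subset p^r\,\Omega(\mathcal G)\otimes C_x^+.
\]
This set is quasi-compact and open. To see it, pass to the finite \'etale cover of $\mathscr S$ parametrizing isomorphisms $T^*/p^r\iso\mathcal G^\vee[p^r]$. Over a small affinoid $\mathrm{Spa}(A,A^+)$ in this cover, the sections of $\mathcal G^\vee[p^r]$ extend to $A^+$ by integrality. They define $\HT$ as a matrix over $A^+/(p^r)$, and the condition becomes a finite list of inequalities $|f|\le|p^r|$.

Define also
\[
X_r=\{W'\in X(C):Q|_{W'}\subset p^r\Omega(G')\}.
\]
Since $\co\Lambda'\subset\Omega(G')\subset\pi^{-1}\co\Lambda'$, these sets form a basis of neighborhoods of $W$. By (ii) and Lemma \ref{lem:lift}, every $G'$ occurs as $\mathcal G_x$ for some $x\in S(\co)$. So, up to isomorphism,
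\begin{equation}\label{match}
\{G':W'\in X_r\}=\{\mathcal G_x:x\in\mathscr U_r(C)\}.
\end{equation}

\begin{lemma}\label{lem:Z}
The intersection $\mathscr Z=\bigcap_r\mathscr U_r$ is the set of $x$ with $\mathcal G_x\iso G_{\co_x}$, and $\mathrm{sp}(\mathscr Z)=\overline{\mathcal C}$.
\end{lemma}

\begin{proof}
By compactness of $\mathrm{GL}_h(\Z_p)$, a point lies in $\mathscr Z$ if and only if $\HT(Q)=0$ for some trivialization of the Tate module. The first claim now follows from the Scholze-Weinstein classification over $C_x$.

If $x\in\mathscr Z$, the generic point of $\mathrm{Spec}\,R_x$ maps to $\mathcal C$, and so $\mathrm{sp}(x)\in\overline{\mathcal C}$. Conversely, any point of $\overline{\mathcal C}$ is the center of a valuation ring $R\subset k'$ at some $y\in\mathcal C(k')$. We may take $k'$ to be the residue field of a field $C'$ as in Lemma \ref{lem:lift}. Lift $y$ by that lemma, and take for $C_x^+$ the preimage of $R$ in $\co'$.
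\end{proof}


\subsection{Proof of Theorem \ref{E}}


The constructible set $\mathrm{sp}^{-1}(\overline{\mathcal C})$ contains $\mathscr Z$. By compactness it contains $\mathscr U_r$ for all large $r$. In the other direction, if $y\in\overline{\mathcal C}(k)$ then $\mathscr U_r\cap\mathrm{sp}^{-1}(y)$ is constructible and nonempty, and so has a $C$-point. Therefore
\[
\mathrm{sp}(\mathscr U_r(C))=\overline{\mathcal C}(k)
\]
for all large $r$. Together with (\ref{match}), this proves the first claim of the theorem.

If $G_k$ is isoclinic then $\mathcal C$ is finite, so $\overline{\mathcal C}=\mathcal C$ and (2) holds. If (2) holds then the proper variety $\overline{\mathcal C}$ lies in one Ekedahl-Oort stratum. It is finite by (ii), and $G_k$ is isoclinic by (iii).

It remains to compare (1) and (3). Fix a generator $e$ of $\det\Omega(G)$, and let $\Delta e$ generate $\det(\co\Lambda)$. By Theorem \ref{A}, the length of $\co\Lambda/[\Lambda]$ is $d/(p-1)-\ord(\Delta)$. Let $\mathscr Y\subset\mathscr S$ be the set of $x$ at which the $d\times d$ minors of
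\[
\HT:T_p(\mathcal G_x^\vee)\to\Omega(\mathcal G)\otimes C_x^+
\]
generate the ideal $\Delta C_x^+$. This condition depends only on $\HT$ modulo $p^{d+1}$, so $\mathscr Y$ is quasi-compact and open by the argument used for $\mathscr U_r$. By (\ref{match}), condition (3) says that $\mathscr U_r\smallsetminus\mathscr Y$ has no $C$-point for large $r$. This happens if and only if it is empty for large $r$, that is, if and only if $\mathscr Z\subset\mathscr Y$.

Let $x\in\mathscr Z$, and choose $\iota:\mathcal G_x\iso G_{\co_x}$, with reduction $\overline\iota$ over $k_x$. The $d$-fold exterior products of elements in the image of $\HT$ span $\Delta C_x^+\cdot\iota^*e$. Hence $x\in\mathscr Y$ if and only if $\iota^*e$ generates $\omega\otimes C_x^+$, or equivalently
\begin{equation}\label{generate}
\overline\iota^*e\in\omega\otimes k_x\quad\mbox{generates}\quad\omega\otimes R_x.
\end{equation}

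Suppose $G_k$ is isoclinic. Then $\mathrm{Spec}\,R_x\to S_k$ factors through a $k$-point of $\mathcal C$. Homomorphisms of $p$-divisible groups are unchanged by an extension of algebraically closed fields, so $\overline\iota$ is defined over $k$. Thus (\ref{generate}) holds for every $x\in\mathscr Z$.

Suppose $G_k$ is not isoclinic. Choose an integral curve in $\mathcal C$, and an isomorphism $\overline\iota$ between $\mathcal G$ and $G_k$ over an algebraic closure of its function field. The vector $\overline\iota^*e$ is defined over a finite extension. It is therefore a nonzero rational section of $\omega$ on a smooth projective curve mapping nonconstantly to $S_k$. By (iv) this section has a zero. Extend the valuation at that zero, and lift as in the proof of Lemma \ref{lem:Z}. We obtain a point $x\in\mathscr Z$ at which (\ref{generate}) fails, and so (3) fails. \qed


\end{document}
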